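# The sample complexity of quantum state tomography for arbitrary measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** How accurately a density matrix can be reconstructed depends on the measurements that an experiment can perform. We determine the optimal trace-norm accuracy for every family of single-copy measurements, which may be used adaptively. In dimension $d$, the number of copies needed for an error $\varepsilon\le c\,d^{-1/2}$ is $\Gamma/\varepsilon^2$ up to absolute constants, where $\Gamma$ is the value of an explicit convex–concave program. A non-adaptive weighted least squares estimator attains this bound. The range of $\varepsilon$ is sharp in general, because beyond it the positivity constraint can reduce the number of copies. In infinite dimensions, a similar program gives the optimal rate of convergence under polynomial decay conditions up to a factor $\sqrt{\ln n}$, and a Tikhonov estimator attains it. In contrast, maximum likelihood and quantum relative entropy regularization can require a factor of order $d^2$ more copies than necessary, for every choice of the regularization parameter. As an application, we show that tomography of $N$ qubits by adaptive separable measurements requires $\Theta(10^N/\varepsilon^2)$ copies.

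## 1 Introduction

In quantum state tomography an unknown state $\rho$, a positive semidefinite operator of trace $1$ on a separable Hilbert space $\mathcal H$, is reconstructed from measurements on identically prepared systems. The experiment dictates which measurements are available. In optical homodyne tomography and in photon-induced near-field electron microscopy (PINEM) one chooses a phase [5, 24]. In a register of qubits one typically chooses a basis for each qubit.

We describe an experiment by an arbitrary set $\mathfrak M$ of measurements, that is, of positive operator valued measures $M$ on standard Borel spaces. The outcome of $M$ has the law $\operatorname{tr}(\rho M(\cdot))$. A *protocol* measures $n$ copies of $\rho$ one after another. It selects each measurement from $\mathfrak M$ as a measurable function of the earlier outcomes and a random seed, and finally returns a self-adjoint operator $\hat\rho$. The best accuracy on a class $K$ of states is

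$$
R_n(K):=\inf_{\text{protocols}}\ \sup_{\rho\in K}\ \mathbb E_\rho\|\hat\rho-\rho\|_1 .
$$

We write $R_n$ if $K$ consists of all states.

Oberender and Hohage [23] proved that variational regularization with the quantum relative entropy converges as a deterministic noise level tends to zero. They ask for a statistical theory for Poisson data and for rates under decay conditions. They also point out that projecting an unconstrained estimate onto the states may waste the stabilizing effect of positivity. These problems lead to a common question: given $\mathfrak M$, how large is $R_n(K)$, and which method attains it?

Answers are known for particular families. If all single-copy measurements on $\mathbb C^d$ are allowed, $\Theta(d^3/\varepsilon^2)$ copies are necessary and sufficient for error $\varepsilon$ [13, 15, 19], even with adaptivity [9]. Extensions to joint measurements on several copies are given in [17, 22]. For single-qubit measurements on $N$ qubits, the best bounds we know are $O(10^N/\varepsilon^2)$ and $\Omega(10^N/(\sqrt N\varepsilon^2))$ [1, 2]. For homodyne tomography and PINEM, rates for specific estimators were derived in [5, 26].

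For general measurements, optimal linear reconstruction in mean square was studied in [10, 28]. The inverse Fisher information was recently related to the sample complexity of estimating individual parameters or lists of observables at high precision [8, 20]. These results do not give the trace-norm risk of a general measurement.

We will show that for every informationally complete family on $\mathbb C^d$ and every $n$,

$$
\frac1{150}\min\Big\{\sqrt{\Gamma/n},\ d^{-1/2}\Big\}\le R_n\le 3\sqrt{\Gamma/n},
$$

where $\Gamma=\Gamma(\mathfrak M)$ is the value of the program (7) below (Theorem 2.5). The upper bound is attained by a non-adaptive linear estimator whose negative eigenvalues are removed at the end. For errors below a constant times $d^{-1/2}$, neither adaptivity nor any other use of positivity can therefore gain more than a constant factor in the worst case. The threshold $d^{-1/2}$ cannot be improved in general (Proposition 3.2). For families with an irreducible symmetry it improves to order $(\ln d)^{-1/2}$, and for separable measurements it becomes a constant (Theorem 4.2). Theorem 2.6 treats infinite dimensions under a decay condition $\rho\preceq A\rho_0$. Both main theorems also hold for Poisson data. Theorem 3.3 shows that the method of [23] is not optimal for general measurements.

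The main new observation is that the optimality conditions of a single convex program supply both hypotheses needed for a trace-norm lower bound against adaptive protocols. Several ingredients are borrowed. The form of the program is suggested by the noncommutative Khintchine inequality of Lust-Piquard and Pisier [21], and the truncation in Lemma 2.4 follows Haagerup and Musat [14]. One of the optimality conditions is of Kiefer–Wolfowitz type [18]. Assouad's method was used against adaptive designs in [4], and for tomography in [1]. The proof of Theorem 2.6 follows the duality scheme of Juditsky and Nemirovski [16], who showed that linear estimators are nearly optimal on spectratopes for Gaussian noise and a fixed design.

Section 2 proves the main results. Section 3 discusses the computation of $\Gamma$, the role of positivity, and variational regularization. Section 4 contains the applications.

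## 2 Optimal accuracy of a family of measurements

Until Theorem 2.6 we take $\mathcal H=\mathbb C^d$ with $d\ge2$. The symbols $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the operator, trace and Hilbert–Schmidt norms. Let $V$ be the real space of traceless Hermitian matrices with $\langle X,Y\rangle=\operatorname{tr}(XY)$, and let $\Pi$ be the orthogonal projection onto $V$. We write $X\otimes X$ for the operator $\langle X,\cdot\rangle X$ and $\operatorname{Tr}$ for the trace of operators acting on matrices. Finally,

$$
\mathcal S:=\{\text{states }\sigma:\ \sigma\succeq I/(2d)\}.
$$

### 2.1 Properties of the Bures norm and the Fisher information

For a state $\sigma\succ0$ with eigenvalues $\sigma_j$, put $\Omega_\sigma L:=\frac12(\sigma L+L\sigma)$. The Bures norm of a Hermitian matrix $X$ is given, in an eigenbasis of $\sigma$, by

$$
\|X\|_\sigma^2:=\operatorname{tr}(X\,\Omega_\sigma^{-1}X)=\sum_{j,k}\frac{2|X_{jk}|^2}{\sigma_j+\sigma_k}.
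$$

**Lemma 2.1.** *For Hermitian $X$ and $Z$ we have $\operatorname{tr}(ZX)\le(\operatorname{tr}\sigma Z^2)^{1/2}\|X\|_\sigma$. In particular, $\|X\|_2\le\|X\|_1\le\|X\|_\sigma$. If $\sigma\in\mathcal S$, then $\|\sigma^{-1/2}X\sigma^{-1/2}\|_2^2\le2d\|X\|_\sigma^2$.*

*Proof.* The first claim is the Cauchy–Schwarz inequality, since $\operatorname{tr}(Z\Omega_\sigma Z)=\operatorname{tr}\sigma Z^2$. The choice $Z=\operatorname{sign}X$ gives the second. The third follows from $\frac1{\sigma_j\sigma_k}=\frac2{\sigma_j+\sigma_k}\cdot\frac12(\sigma_j^{-1}+\sigma_k^{-1})$. ∎

For an operator $C\succeq0$ on $V$, extended by zero to all Hermitian matrices, define

$$
\mathcal V_\sigma(C):=\operatorname{Tr}(\Omega_\sigma^{-1}C).
$$

This is the mean squared Bures norm of a centered random matrix with covariance $C$. We set $\mathcal V_\sigma(B^{-1})=\infty$ if $B$ is singular.

A measurement can be written as $M(dy)=\omega(y)\,\nu(dy)$, where $\nu=\operatorname{tr}M(\cdot)$ and each $\omega(y)$ is a state. Its forward operator is $(TX)(y)=\operatorname{tr}(X\omega(y))$. At a state $\rho\succ0$, the score and the Fisher operator on $V$ are

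$$
S_\rho:=\frac{\Pi\omega}{T\rho},\qquad F^M_\rho:=\int S_\rho\otimes S_\rho\ T\rho\,d\nu .
$$

Thus $\langle X,F_\rho^MX\rangle=\int (TX)^2/T\rho\,d\nu$. Since $\int\Pi\omega\,d\nu=\Pi I=0$, every state $\rho'$ satisfies

$$
\int S_\rho\,T\rho'\,d\nu=F_\rho^M(\rho'-\rho).\tag{1}
$$

A *design* $\mu$ is a finitely supported probability measure on $\mathfrak M$. We identify it with the measurement that draws $M$ from $\mu$, applies it, and records both $M$ and the outcome. Then $F^\mu_\rho=\sum_M\mu(M)F_\rho^M$, and the kernel of this operator does not depend on $\rho$. The family $\mathfrak M$ is *informationally complete* if some $F_\rho^\mu$ is invertible. Otherwise two orthogonal states have identical statistics, and $R_n\ge1$.

**Lemma 2.2.** *The following hold for positive definite arguments.*

1. *The map $(\sigma,B)\mapsto\mathcal V_\sigma(B^{-1})$ is jointly convex.*
2. *If $F_\rho^\mu$ is invertible, then $\rho\mapsto\mathcal V_\sigma((F^\mu_\rho)^{-1})$ is concave.*
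3. *For $F\succeq0$, the map $Q\mapsto\mathcal V_\sigma((Q^{-1}+F)^{-1})$ is concave.*

*Proof.* The first statement is a case of the Lieb–Ando convexity theorem [3], and it can be checked directly. Along a line with parameter $s$, both $\Omega_\sigma$ and $B$ are affine. By simultaneous diagonalization, their inverses have the forms $\sum_i a_i\otimes a_i/(1+s\alpha_i)$ and $\sum_j b_j\otimes b_j/(1+s\beta_j)$. Hence

$$
\mathcal V_\sigma(B^{-1})=\sum_{i,j}\frac{\langle a_i,b_j\rangle^2}{(1+s\alpha_i)(1+s\beta_j)},
$$

and each nonzero term is log-convex in $s$.

For the other statements, note that $\mathcal V_\sigma(C)$ is a sum of terms $\langle Y,CY\rangle$ with fixed $Y\in V$. We have

$$
\langle Y,(F^\mu_\rho)^{-1}Y\rangle=\min\Big\{\int g^2\,T\rho\,d\nu:\ \int g\,\Pi\omega\,d\nu=Y\Big\},
$$

$$
\langle Y,(Q^{-1}+F)^{-1}Y\rangle=\min_{U\in V}\big\{\langle Y-FU,Q(Y-FU)\rangle+\langle U,FU\rangle\big\}.
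$$

The minimizers are $g=T((F_\rho^\mu)^{-1}Y)/T\rho$ and $U=(Q^{-1}+F)^{-1}Y$. Both expressions are minima of affine functions of $\rho$ and $Q$, respectively. ∎

We also need the derivatives of these functions. Given $\sigma$ and $B\succ0$, let $(E_i)$ be an orthonormal eigenbasis of $B^{-1/2}\Pi\,\Omega_\sigma^{-1}B^{-1/2}$ on $V$. Put

$$
H_i:=B^{-1/2}E_i,\qquad L_i:=\Omega_\sigma^{-1}H_i,\qquad w_i:=\|H_i\|_\sigma^2=\operatorname{tr}\sigma L_i^2 .
$$

Then

$$
B^{-1}=\sum_iH_i\otimes H_i,\qquad \langle H_i,BH_i\rangle=1,\qquad \operatorname{tr}(L_iH_j)=w_i\delta_{ij},\tag{2}
$$

and $\mathcal V_\sigma(B^{-1})=\sum_iw_i$. Differentiating the inverses gives the following directional derivatives, where $F=F_\rho^\mu$ in (4) and $C=(Q^{-1}+F)^{-1}$ in (5):

$$
\partial_{(\dot\sigma,\dot B)}\,\mathcal V_\sigma(B^{-1})=-\operatorname{tr}\Big(\dot\sigma\sum_iL_i^2\Big)-\sum_iw_i\langle H_i,\dot BH_i\rangle,\tag{3}
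$$

$$
\partial_{\dot\rho}\,\mathcal V_\sigma(F^{-1})=\int\|F^{-1}S_\rho\|_\sigma^2\ T\dot\rho\,d\nu,\tag{4}
$$

$$
\partial_{\dot Q}\,\mathcal V_\sigma(C)=\operatorname{Tr}\big(\Omega_\sigma^{-1}CQ^{-1}\dot QQ^{-1}C\big).\tag{5}
$$

### 2.2 A lower bound for adaptive protocols

Fix a state $\rho_*\succ0$ and an operator $B_0\succeq0$ on $V$. Let $\mathcal F$ be the closure of $\{F^\mu_{\rho_*}:\mu\text{ a design}\}$. It is convex, and it is compact because $\langle X,F^\mu_{\rho_*}X\rangle\le d\|\rho_*^{-1}\|\,\|X\|_2^2$. Assume that

$$
w:=\inf_{\sigma\in\mathcal S,\ \mu}\mathcal V_\sigma\big((B_0+nF^\mu_{\rho_*})^{-1}\big)<\infty .
$$

The objective tends to infinity near singular operators, so the infimum is attained on $\mathcal S\times\mathcal F$. Let $(\sigma,F)$ be any minimizer, and take the decomposition (2) for $B=B_0+nF$.

**Lemma 2.3.** *We have*

$$
\sum_iL_i^2\preceq2wI\qquad\text{and}\qquad\sum_iw_i\langle H_i,F^M_{\rho_*}H_i\rangle\le\frac wn\quad\text{for all }M\in\mathfrak M .
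$$

*Proof.* By (3) and minimality, $\operatorname{tr}(\sigma'\sum_iL_i^2)\le\operatorname{tr}(\sigma\sum_iL_i^2)=w$ for all $\sigma'\in\mathcal S$. Taking $\sigma'=\frac12(vv^*+I/d)$ for unit vectors $v$ gives the first claim. Moving $F$ towards $F^M_{\rho_*}$ gives

$$
\sum_iw_i\langle H_i,F^M_{\rho_*}H_i\rangle\le\sum_iw_i\langle H_i,FH_i\rangle .
$$

The second claim follows since $n\langle H_i,FH_i\rangle\le\langle H_i,BH_i\rangle=1$. ∎

The second inequality says that no available measurement learns much about the coefficients of the $H_i$. The first turns uncertainty about these coefficients into an error in the trace norm.

**Lemma 2.4.** *Let $z$ be uniform on $\{\pm1\}^{d^2-1}$ and put $G_z:=\sum_iz_iH_i$. Let $K$ be a set of states, $\rho_c\in K$ and $0<t\le1/5$. Suppose that with probability at least $0.99$ the matrix $\rho_z:=\rho_c+tG_z$ belongs to $K$ and satisfies $\rho_z\succeq\rho_*/2$. Then*

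$$
R_n(K)\ge t\sqrt w/30 .
$$

*Proof.* Fix a protocol with worst-case risk $R<\infty$ on $K$. Let $\mathcal Z$ be the set of $z$ with the two stated properties. Run the protocol on $\rho_z$ if $z\in\mathcal Z$, and on $\rho_c$ otherwise. Denote by $Y$ the whole record, including the seed, and by $\mathbb P_z$ its law. Put

$$
\xi:=z-\mathbb E[z\mid Y],\qquad X:=\sum_i\xi_iH_i=G_z-\mathbb E[G_z\mid Y].
$$

*Step 1: the signs remain uncertain.* Let $z^i$ be $z$ with the $i$-th sign flipped, and let $M_s$ be the measurement used in round $s$. If $z,z^i\in\mathcal Z$, the chain rule and the bound $\mathrm{KL}\le\chi^2$ give

$$
\mathrm{KL}(\mathbb P_z,\mathbb P_{z^i})\le8t^2\,\mathbb E_z\sum_{s=1}^n\langle H_i,F^{M_s}_{\rho_*}H_i\rangle .
$$

Here we used $\rho_z-\rho_{z^i}=\pm2tH_i$ and $\rho_{z^i}\succeq\rho_*/2$. The measure $\mathbb P_z$ on the right is the same for all $i$. By Lemma 2.3, the sum of these divergences with weights $w_i/w$ is therefore at most $8t^2$. For each $i$, the probability that $z$ or $z^i$ lies outside $\mathcal Z$ is at most $0.02$. Pinsker's and Jensen's inequalities now yield

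$$
\sum_i\frac{w_i}w\,\mathbb E\,\mathrm{TV}(\mathbb P_z,\mathbb P_{z^i})\le0.02+2t\le0.42 .
$$

The quantity $\mathbb E|\mathbb E[z_i\mid Y]|$ is the total variation distance between the laws of $Y$ given $z_i=1$ and given $z_i=-1$. By convexity it is at most $\mathbb E\,\mathrm{TV}(\mathbb P_z,\mathbb P_{z^i})$. Since $\mathbb E\xi_i^2\ge1-\mathbb E|\mathbb E[z_i\mid Y]|$, we obtain

$$
0.58\,w\le\sum_iw_i\,\mathbb E\xi_i^2=\mathbb E\|X\|_\sigma^2\le w .\tag{6}
$$

*Step 2: passage to the trace norm.* Put $A_i:=L_i/\sqrt w$ and $W:=\sum_iz_iA_i$. By (2), (6) and $\mathbb Ez_i\xi_i=\mathbb E\xi_i^2$,

$$
\mathbb E\operatorname{tr}(WX)\ge0.58\sqrt w .
$$

Lemma 2.3 gives $\sum_iA_i^2\preceq2I$. Expanding the fourth power, we find

$$
\mathbb EW^4\preceq\sum_{i,j}\big(A_i^2A_j^2+A_iA_j^2A_i+A_iA_jA_iA_j\big)\preceq12\,I .
$$

Indeed, the third sum is bounded by the second, as one sees by summing $(A_iA_j-A_jA_i)^*(A_iA_j-A_jA_i)\succeq0$ over $i$ and $j$.

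Write $W=U+Z$, where $U$ is obtained by clipping the eigenvalues of $W$ to $[-4,4]$. Since $(|x|-4)_+\le x^2/16$, we have $Z^2\preceq W^4/256$. Lemma 2.1, the Cauchy–Schwarz inequality and (6) give

$$
\mathbb E\operatorname{tr}(ZX)\le\sqrt{12/256}\,\sqrt w\le0.22\sqrt w .
$$

Hence $4\,\mathbb E\|X\|_1\ge\mathbb E\operatorname{tr}(UX)\ge0.36\sqrt w$.

*Step 3: conclusion.* Put $\hat G:=(\hat\rho-\rho_c)/t$. By Jensen's inequality, $\mathbb E\|X\|_1\le2\,\mathbb E\|G_z-\hat G\|_1$. For every $z$ we have $\|G_z\|_1\le\|G_z\|_\sigma=\sqrt w$. Treating $z\in\mathcal Z$ and $z\notin\mathcal Z$ separately gives $\mathbb E\|G_z-\hat G\|_1\le R/t+0.01\sqrt w$. Thus $R\ge(0.045-0.01)\,t\sqrt w$. ∎

### 2.3 Main results

We use two standard theorems. The first is the minimax theorem of Kneser and Fan [11]. If a real function $f(a,b)$ is concave and continuous in $a$ on a compact convex set, and convex in $b$ on a convex set, then $\max_a\inf_bf=\inf_b\max_af$. The second is the following bound [27] for Hermitian $d\times d$ matrices $A_i$ and independent uniform signs $z_i$:

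$$
\mathbb P\Big(\Big\|\sum_iz_iA_i\Big\|\ge u\Big)\le2d\exp\Big(-\frac{u^2}{2\|\sum_iA_i^2\|}\Big).
$$

For a Hermitian matrix $\tilde\rho$ of trace $1$, put $[\tilde\rho]:=\tilde\rho_+/\operatorname{tr}\tilde\rho_+$. Its trace-norm distance to $\tilde\rho$ is $2\operatorname{tr}\tilde\rho_-$, and no state is closer. Hence $\|[\tilde\rho]-\rho\|_1\le2\|\tilde\rho-\rho\|_1$ for every state $\rho$.

We define

$$
\Gamma:=\max_{\rho\in\mathcal S}\ \inf_{\sigma\in\mathcal S,\ \mu}\ \mathcal V_\sigma\big((F_\rho^\mu)^{-1}\big).\tag{7}
$$

An *optimal triple* $(\rho_*,\sigma,F)$ consists of a maximizer $\rho_*$ and a corresponding minimizer $(\sigma,F)\in\mathcal S\times\mathcal F$.

**Theorem 2.5.** *Let $\mathfrak M$ be an informationally complete family of measurements on $\mathbb C^d$. Let $(\rho_*,\sigma,F)$ be an optimal triple, and put*

$$
\kappa:=\|\sigma\|\,\|\sigma^{-1}\|,\qquad\varepsilon_0:=\min\{d,\ \kappa\ln(200d)\}^{-1/2}.
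$$

*Then for all $n\ge1$,*

$$
\frac1{150}\min\big\{\sqrt{\Gamma/n},\ \varepsilon_0\big\}\le R_n\le3\sqrt{\Gamma/n}.
$$

*The upper bound is attained by the non-adaptive estimator $[\tilde\rho]$ with $\tilde\rho$ given by (8). In particular, for $\varepsilon<\varepsilon_0/150$ the number of copies needed for error $\varepsilon$ lies between $\Gamma/(150\varepsilon)^2$ and $\lceil9\Gamma/\varepsilon^2\rceil$.*

*Proof.* *Lower bound.* We apply Section 2.2 with $B_0=0$, so that $w=\Gamma/n$, and take $\rho_c=\frac12(\rho_*+\sigma)$. If $t\|\sigma^{-1/2}G_z\sigma^{-1/2}\|\le\frac12$, then $\rho_z$ is a state and $\rho_z\succeq\rho_*/2$.

By Lemma 2.1, $\|\sigma^{-1/2}G_z\sigma^{-1/2}\|\le\sqrt{2dw}$ for all $z$. So Lemma 2.4 applies with $t=\min\{1/5,(8dw)^{-1/2}\}$. This proves the bound with $d^{-1/2}$ in place of $\varepsilon_0$.

Next write $\sigma^{-1/2}H_i\sigma^{-1/2}=\frac12(D_i+D_i^*)$ with $D_i=\sigma^{1/2}L_i\sigma^{-1/2}$. By Lemma 2.3, both $\sum_iD_iD_i^*$ and $\sum_iD_i^*D_i$ are at most $2\kappa wI$. Therefore

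$$
\sum_i(\sigma^{-1/2}H_i\sigma^{-1/2})^2\preceq\frac12\sum_i(D_iD_i^*+D_i^*D_i)\preceq2\kappa wI .
$$

By the tail bound, $\|\sigma^{-1/2}G_z\sigma^{-1/2}\|\le2\sqrt{\kappa w\ln(200d)}$ with probability at least $0.99$. Lemma 2.4 with $t=\min\{1/5,(16\kappa w\ln(200d))^{-1/2}\}$ gives the remaining case.

*Upper bound.* By Lemma 2.2, the minimax theorem applies to (7), with $\mu$ restricted to designs whose Fisher operator is invertible. So there are $\bar\sigma\in\mathcal S$ and a design $\mu$ with

$$
\max_{\rho\in\mathcal S}\mathcal V_{\bar\sigma}\big((F_\rho^\mu)^{-1}\big)\le\tfrac98\Gamma .
$$

Let $\bar\rho$ attain this maximum and put $\bar F=F^\mu_{\bar\rho}$. Measure every copy with $\mu$, obtaining $Y_1,\dots,Y_n$, and set

$$
\tilde\rho:=\bar\rho+\frac1n\sum_{s=1}^n\bar F^{-1}S_{\bar\rho}(Y_s).\tag{8}
$$

This estimator is unbiased by (1). By (4) and the maximality of $\bar\rho$, every $\rho'\in\mathcal S$ satisfies

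$$
\int\|\bar F^{-1}S_{\bar\rho}\|_{\bar\sigma}^2\,T\rho'\,d\nu\le\int\|\bar F^{-1}S_{\bar\rho}\|_{\bar\sigma}^2\,T\bar\rho\,d\nu=\mathcal V_{\bar\sigma}(\bar F^{-1})\le\tfrac98\Gamma .
$$

Any state $\rho$ satisfies $\rho\preceq2\rho'$ with $\rho'=\frac12(\rho+I/d)\in\mathcal S$. Hence $\mathbb E_\rho\|\tilde\rho-\rho\|_{\bar\sigma}^2\le9\Gamma/(4n)$. Lemma 2.1 gives $\mathbb E_\rho\|[\tilde\rho]-\rho\|_1\le3\sqrt{\Gamma/n}$. ∎

Now let $\mathcal H$ be any separable Hilbert space, and let $\rho_0$ be a state with eigenvalues $\lambda_1\ge\lambda_2\ge\dots$. For $A\ge2$ we consider the class

$$
K_A:=\{\text{states }\rho:\ \rho\preceq A\rho_0\}.
$$

This is a decay condition: in the eigenbasis of $\rho_0$ it implies $|\rho_{jk}|\le A\sqrt{\lambda_j\lambda_k}$.

Choose $d\ge2$ with $\lambda_d>0$. Let $P_d$ project onto the first $d$ eigenvectors, and put

$$
\delta_d:=\sum_{j>d}\lambda_j,\qquad\rho_d:=P_d\rho_0P_d/(1-\delta_d).
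$$

The measurements $P_dM(\cdot)P_d$ form a family on $\mathbb C^d$, to which the notation above refers. Let $\mathcal Q$ be the set of operators $\sum_iX_i\otimes X_i$ on $V$ with $\sum_iX_i\rho_d^{-1}X_i\preceq\rho_d$. The last sum is a linear and monotone function of the operator. Thus $\mathcal Q$ is compact and convex, and $0\preceq Q'\preceq Q\in\mathcal Q$ implies $Q'\in\mathcal Q$. Define $\gamma_{n,d}>0$ by

$$
\gamma_{n,d}^2:=\sup_{0\prec Q\in\mathcal Q}\ \inf_{\sigma\in\mathcal S,\ \mu}\ \mathcal V_\sigma\big((Q^{-1}+nF^\mu_{\rho_d})^{-1}\big).\tag{9}
$$

**Theorem 2.6.** *Let $\mathfrak M$ be any family of measurements on $\mathcal H$, and assume $A\delta_d\le1/2$. Then for all $n\ge1$,*

$$
\frac{\gamma_{n,d}}{90\sqrt{\ln(200d)}}\le R_n(K_A)\le6A\,\gamma_{n,d}+2(n+1)\sqrt{A\delta_d}.
$$

*The upper bound is attained by the non-adaptive estimator $[\tilde\rho]$ with $\tilde\rho$ given by (10).*

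*Proof.* *Lower bound.* We only use states supported on $P_d\mathcal H$. Replacing $\hat\rho$ by $P_d\hat\rho P_d$ does not increase their error. Fix $0\prec Q\in\mathcal Q$, and apply Section 2.2 with $B_0=Q^{-1}$ and $\rho_*=\rho_c=\rho_d$.

Since $\sum_iH_i\otimes H_i\preceq Q$, we have $\sum_i(\rho_d^{-1/2}H_i\rho_d^{-1/2})^2\preceq I$. Take $t=(8\ln(200d))^{-1/2}\le1/5$. By the tail bound, with probability at least $0.99$,

$$
\tfrac12\rho_d\preceq\rho_z\preceq\tfrac32\rho_d\preceq2\rho_0,
$$

where the last inequality uses $\delta_d\le1/4$. Apply Lemma 2.4 and take the supremum over $Q$.

*Upper bound.* Fix $0\prec Q_0\in\mathcal Q$. The set $\mathcal Q':=\frac12(\mathcal Q+Q_0)\subset\mathcal Q$ is compact and convex, and its elements are invertible. By Lemma 2.2 and the minimax theorem there are $\sigma$ and $\mu$ such that, with $F=F^\mu_{\rho_d}$,

$$
\max_{Q\in\mathcal Q'}\mathcal V_\sigma\big((Q^{-1}+nF)^{-1}\big)\le\tfrac98\gamma_{n,d}^2 .
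$$

Let $Q$ attain this maximum and put $C=(Q^{-1}+nF)^{-1}$. Measure every copy with $\mu$ and set

$$
\tilde\rho:=\rho_d+C\sum_{s=1}^nS_{\rho_d}(Y_s).\tag{10}
$$

First let the true state $\rho'$ satisfy $\rho'\preceq2A\rho_d$, and put $X=\rho'-\rho_d$. By (1), the bias of $\tilde\rho$ is $-CQ^{-1}X$. We have $X\rho_d^{-1}X\preceq4A^2\rho_d$, so $\frac12\big(X\otimes X/(4A^2)+Q_0\big)\in\mathcal Q'$. By (5) and the maximality of $Q$,

$$
\|CQ^{-1}X\|_\sigma^2\le8A^2\,\mathcal V_\sigma(CQ^{-1}C).
$$

The variance of $\tilde\rho$ in the Bures norm is at most

$$
n\int\|CS_{\rho_d}\|_\sigma^2\,T\rho'\,d\nu\le2A\,\mathcal V_\sigma(C\,nF\,C).
$$

Adding the two bounds gives $\mathbb E\|\tilde\rho-\rho'\|_\sigma^2\le8A^2\mathcal V_\sigma(C)\le9A^2\gamma_{n,d}^2$. Hence $\mathbb E\|[\tilde\rho]-\rho'\|_1\le6A\gamma_{n,d}$.

For general $\rho\in K_A$, put $\rho'=P_d\rho P_d/\operatorname{tr}(P_d\rho)$. Since $\operatorname{tr}(P_d\rho)\ge1-A\delta_d\ge1/2$, we have $\rho'\preceq2A\rho_d$. The gentle measurement lemma gives $\|\rho-\rho'\|_1\le2\sqrt{A\delta_d}$. The laws of the data under $\rho$ and $\rho'$ differ by at most $\frac n2\|\rho-\rho'\|_1$ in total variation, and the loss is at most $2$. So the risks at $\rho$ and $\rho'$ differ by at most $(n+1)\|\rho-\rho'\|_1$. ∎

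**Remark 2.7.** Let $d$ be minimal with $2A\delta_d\le n^{-4}$. Then the last term in Theorem 2.6 is $O(1/n)$. This is negligible, since two commuting states in $K_A$ at a distance of order $n^{-1/2}$ already give $R_n(K_A)\ge c(\rho_0)n^{-1/2}$. For fixed $A$ and $\rho_0$, the program (9) therefore determines the optimal rate for every family of measurements. The uncertainty is a factor $O(\sqrt{\ln n})$ if $\lambda_j=O(j^{-\beta})$ for some $\beta>1$, and $O(\sqrt{\ln\ln n})$ if the eigenvalues decay exponentially.

**Remark 2.8 (Poisson data).** Both theorems hold with the same constants if the number of copies is an independent Poisson variable with mean $n$. Step 1 of Lemma 2.4 and the total variation bound above use only the expected number of rounds. In (8) and (10) one sums over all observed outcomes. By Campbell's formulas the mean is unchanged, and the variance equals the second moment bound used in the proofs.

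## 3 Algorithmic approaches

### 3.1 Estimators and duality gap

For data in the form of a normalized histogram $g^{\rm obs}$, the matrix (10) minimizes the Tikhonov functional

$$
n\int\frac{(T\rho-g^{\rm obs})^2}{T\rho_d}\,d\nu+\langle\rho-\rho_d,\ Q^{-1}(\rho-\rho_d)\rangle
$$

over Hermitian matrices of trace $1$. The estimator (8) is obtained by replacing $\rho_d$ by $\bar\rho$ and dropping the penalty. The design, the weights and the penalty are computed once, before any data are taken.

For finitely many measurements with finitely many outcomes, (7) is a finite dimensional convex–concave problem with gradients (3) and (4). Any iterate of a saddle point algorithm gives rigorous bounds on $\Gamma$. To state them, put

$$
h(Z):=\max_{\tau\in\mathcal S}\operatorname{tr}(\tau Z)=\tfrac12\big(\lambda_{\max}(Z)+\operatorname{tr}Z/d\big).
$$

**Proposition 3.1 (Duality gap).** *Let $\rho,\sigma\in\mathcal S$, and let $F=F_\rho^\mu$ be invertible. Take the decomposition (2) for $B=F$, and put $w=\mathcal V_\sigma(F^{-1})$. Then*

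$$
3w-h\Big(\sum_iL_i^2\Big)-\sup_{M\in\mathfrak M}\sum_iw_i\langle H_i,F_\rho^MH_i\rangle\ \le\ \Gamma\ \le\ h\Big(\int\|F^{-1}S_\rho\|_\sigma^2\,\omega\,d\nu\Big).
$$

*At a saddle point both bounds equal $\Gamma$.*

*Proof.* By Lemma 2.2, the objective lies above its tangent (3) in $(\sigma,\mu)$ and below its tangent (4) in $\rho$. Minimizing the first tangent and maximizing the second gives the two bounds. At a saddle point both optima equal $w$, by the first order conditions. ∎

### 3.2 The effect of positivity

Theorem 2.5 shows that positivity gains at most a constant factor in the worst case when $\varepsilon\lesssim d^{-1/2}$. This range cannot be enlarged.

**Proposition 3.2.** *There is an absolute constant $C$ such that for every $d\ge2$ some informationally complete measurement on $\mathbb C^d$ satisfies*

$$
R_n\le C\Big(\frac\Gamma{dn}\Big)^{1/4}\qquad\text{for all }n.
$$

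*Thus $O(\Gamma/(d\varepsilon^4))$ copies suffice for an error $\varepsilon\le1$, which improves on $\Gamma/\varepsilon^2$ by a factor of order $d\varepsilon^2$.*

*Proof.* Split $\mathbb C^d=\mathbb Ce_0\oplus\mathbb C^{d-1}$, and let $\Delta$ delete the two off-diagonal blocks of a matrix. Consider the uniform measurement with effects $d\,uu^*\,du$, where $u$ is Haar distributed on the unit sphere. It has $F_{I/d}=\frac d{d+1}\,\mathrm{id}$, and $(d+1)uu^*-I$ is an unbiased estimator of the state.

Our measurement applies the uniform one to $\rho$ with probability $p=d^{-3}$ and to $\Delta\rho$ otherwise. It records which case occurred. On the off-diagonal blocks, which have real dimension $2(d-1)$, the operator $F_{I/d}$ has the eigenvalue $pd/(d+1)$. Since $\mathcal V_\sigma(F^{-1})\ge\operatorname{Tr}F^{-1}$, we get $\Gamma\ge d^4$. It therefore suffices to prove $R_{2n}=O(k^{-1/2})$ for $n\ge d^3$, where $k:=\lceil\sqrt{pn}\rceil$.

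Let $\tau$ be the lower diagonal block of $\rho$, and let $v\in\mathbb C^{d-1}$ be its off-diagonal column. Positivity gives $vv^*\preceq\tau$. Average $\Delta((d+1)uu^*-I)$ over the first $n$ outcomes. The result estimates $\Delta\rho$ with mean squared Hilbert–Schmidt error at most $2d^2/n$, and hence with mean trace-norm error at most $\sqrt{2/(pn)}$.

Let $\hat\tau$ be the lower block of this estimate. Let $P$ project onto its top $k$ eigenvectors, with $P=I$ if $k\ge d-1$. By Weyl's inequality,

$$
|(I-P)v|^2\le\|(I-P)\tau(I-P)\|\le\frac1k+2\|\hat\tau-\tau\| ,
$$

and the right side has expectation $O(1/k)$.

Among the last $n$ outcomes, keep those measured on $\rho$ itself. Sum the off-diagonal columns of $(d+1)uu^*/(pn)$ over them to obtain an unbiased estimator $\hat v$, independent of $P$. For a unit vector $x\perp e_0$,

$$
\int|\langle x,u\rangle|^2\,|\langle e_0,u\rangle|^2\,\langle u,\rho u\rangle\,du\le\frac2{d(d+1)(d+2)} .
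$$

It follows that $\mathbb E|\langle x,\hat v-v\rangle|^2\le2/(pn)$. Thus $\mathbb E|P\hat v-v|^2\le2k/(pn)+O(1/k)=O(1/k)$. Using $P\hat v$ for the off-diagonal blocks adds $2|P\hat v-v|$ to the trace-norm error, which proves the claim. ∎

### 3.3 Variational regularization

The method of [23], posed on the set of states, is

$$
\hat\rho_n\in\operatorname*{argmin}_\rho\ \mathcal D_n(\rho)+\alpha_n\operatorname{QKL}(\rho,\rho_0),\qquad\operatorname{QKL}(\rho,\rho_0)=\operatorname{tr}\rho(\ln\rho-\ln\rho_0).\tag{11}
$$

The data fidelity $\mathcal D_n$ is either the negative log-likelihood or the squared Euclidean distance between predicted and observed frequencies. The first choice with $\alpha_n=0$ is maximum likelihood estimation.

Maximum likelihood tomography is known to be biased [25] and inadmissible [12]. Least squares under a convex constraint can be polynomially suboptimal in Gaussian models [7]. Theorem 2.5 provides the benchmark needed to quantify such a loss in tomography.

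**Theorem 3.3.** *For every sufficiently large $d$ there are an informationally complete measurement on $\mathbb C^d$ with finitely many outcomes and a state $\rho^\dagger$ with the following property. For both data fidelities, every state $\rho_0\succ0$ and every choice of $\alpha_n\ge0$, which may depend on the data and on $\rho^\dagger$, the minimizers in (11) satisfy*

$$
\liminf_{n\to\infty}\sqrt n\ \mathbb E_{\rho^\dagger}\|\hat\rho_n-\rho^\dagger\|_1\ge\frac{d\,\sqrt\Gamma}{2000}.
$$

At high accuracy, (11) thus needs at least a constant times $d^2$ as many copies as (8). The proof is in the appendix. In the example, the positivity constraint converts noise in many well measured directions into a bias in one poorly measured direction, and the entropy penalty acts in the same direction as this bias. The measurement is constructed for this purpose, and the theorem makes no claim about (11) for PINEM or homodyne data.

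## 4 Applications to quantum state reconstruction

Symmetry often makes (7) explicit.

**Lemma 4.1.** *Let $\mathfrak M$ be informationally complete and invariant, up to relabeling of outcomes, under conjugation by a compact group of unitaries. Then there is an invariant optimal triple. If the group acts irreducibly, this triple has $\rho_*=\sigma=I/d$. In that case $\kappa=1$ and*

$$
\Gamma=d\,\inf_\mu\operatorname{Tr}\big(F^\mu_{I/d}\big)^{-1}.
$$

*Proof.* The infimum in (7) is a concave, upper semicontinuous and invariant function of $\rho$. So the group average of a maximizer is a maximizer. At an invariant $\rho_*$, the group average of a minimizer in $\mathcal S\times\mathcal F$ is a minimizer, by Lemma 2.2. In the irreducible case, Schur's lemma shows that $I/d$ is the only invariant state. ∎

### 4.1 Local measurements on composite systems

Let $\mathcal H=\mathbb C^{d_1}\otimes\dots\otimes\mathbb C^{d_N}$ with all $d_j\ge2$, and put $d=\prod_jd_j$. A measurement is *separable* if all states $\omega(y)$ are separable. This includes all measurements of a copy by local operations and classical communication.

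**Theorem 4.2.** *For the family of all separable measurements,*

$$
\Gamma=\prod_{j=1}^N\big(d_j^3+d_j^2-d_j\big)-1,\qquad c\min\big\{1,\sqrt{\Gamma/n}\big\}\le R_n\le3\sqrt{\Gamma/n}
$$

*for all $n$, with an absolute constant $c>0$. For qubits, $\Gamma=10^N-1$, and uniformly random Pauli bases attain the upper bound.*

*Proof.* The family is invariant under local unitaries, which act irreducibly. Let $u$ be a product of independent Haar distributed unit vectors. The product of the uniform measurements has the Fisher operator $F_0$ at $I/d$ given by $\langle X,F_0X\rangle=d^2\,\mathbb E\langle u,Xu\rangle^2$.

For any separable measurement, $\langle X,F_{I/d}^MX\rangle=d\int(\operatorname{tr}X\omega)^2d\nu$, and $\nu$ has mass $d$. Decompose $\omega$ into pure product states and use the convexity of the square. This shows that the group average of $F^M_{I/d}$ is at most $F_0$. By Lemma 4.1, $(I/d,I/d,F_0)$ is therefore an optimal triple.

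On all Hermitian matrices, the form defining $F_0$ is a tensor product. Its $j$-th factor has the eigenvalue $d_j$ on the identity and $d_j/(d_j+1)$ on the traceless matrices. Removing the contribution of the global identity gives

$$
\Gamma=d\operatorname{Tr}F_0^{-1}=\prod_j\big(1+(d_j^2-1)(d_j+1)\big)-1 .
$$

The six Pauli eigenvectors form a projective $2$-design. So the random Pauli measurement also has the Fisher operator $F_0$. It is invariant under the Pauli group, and by Lemma 4.1 it has the same $\Gamma$. The upper bounds now follow from Theorem 2.5.

For the lower bound we use a theorem of Bandeira, Boedihardjo and van Handel [6]. Let $L_i$ be Hermitian $d\times d$ matrices, orthogonal in the Hilbert–Schmidt inner product, and let $g_i$ be independent standard Gaussians. With $a=\|\sum_iL_i^2\|^{1/2}$ and $b=\max_i\|L_i\|_2$, their result gives

$$
\mathbb E\Big\|\sum_ig_iL_i\Big\|\le2a+C(\ln d)^{3/4}\sqrt{ab}
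$$

for an absolute constant $C$. In Section 2.2 we now have $w=\Gamma/n$ and $L_i=dH_i$, and these matrices are orthogonal. Lemma 2.3 gives $a^2\le2w$. Moreover,

$$
b^2=\frac{d^2\|F_0^{-1}\|}n=\frac1n\prod_jd_j(d_j+1)\le2w\prod_j\frac{d_j+1}{d_j^2+d_j-1}\le2w\,d^{-1/2}.
$$

The Gaussian expectation is therefore $O(\sqrt w)$. Replacing the $g_i$ by signs increases it by at most a factor $\sqrt{\pi/2}$. By Markov's inequality, $d\|G_z\|\le C'\sqrt w$ with probability at least $0.99$, for an absolute constant $C'$. Apply Lemma 2.4 with $\rho_c=I/d$ and $t=\min\{1/5,1/(2C'\sqrt w)\}$. ∎

For qubits, this removes the factor $\sqrt N$ between the bounds of [1, 2], and it shows that classical communication between the qubits gains only a constant factor. For $N=1$ it recovers the adaptive lower bound of [9].

### 4.2 Homodyne tomography and PINEM

In both experiments the outcome density at phase $\theta$ has the form

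$$
\sum_{j,l}\rho_{jl}\,e^{\mathrm i(l-j)\theta}\,u_j(x)u_l(x)
$$

with real orthonormal functions $u_j$. For homodyne tomography these are the Hermite functions on $\mathbb R$. For PINEM with coupling $g\ne0$ they are the Bessel functions $u_j(x)=J_{x-j}(2|g|)$ on $\mathbb Z$, and $dx$ denotes counting measure. Let $\mathfrak M$ consist of all phases. Both families are informationally complete [5, 26].

Theorem 2.6 applies to these families as they stand, and also to inefficient detectors and to heterodyne detection. It does not need the weak-$*$ continuity of the forward operator, which fails for homodyne tomography [23].

For states supported on $d$ consecutive levels, numbered $1,\dots,d$, the program (7) reduces to $2d$ variables. For a positive probability vector $p$ and $0\le k<d$, define

$$
G^{(k)}_{jl}(p):=\int\frac{u_ju_{j+k}u_lu_{l+k}}{\sum_ap_au_a^2}\,dx,\qquad1\le j,l\le d-k .
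$$

**Corollary 4.3.** *We have*

$$
\Gamma=\max_p\min_s\Bigg\{\sum_{j=1}^d\frac{\big(G^{(0)}(p)^{-1}\big)_{jj}-p_j^2}{s_j}+4\sum_{k=1}^{d-1}\sum_{j=1}^{d-k}\frac{\big(G^{(k)}(p)^{-1}\big)_{jj}}{s_j+s_{j+k}}\Bigg\},
$$

*where $p$ and $s$ range over probability vectors with entries at least $1/(2d)$. The uniform design on $2d-1$ equidistant phases has the same value of $\Gamma$. In the range of Theorem 2.5, no adaptive choice of phases improves on it by more than a constant factor.*

*Proof.* Apply Lemma 4.1 to the unitaries $\operatorname{diag}(e^{\mathrm ij\theta})$. We may take $\rho_*=\operatorname{diag}(p)$ and $\sigma=\operatorname{diag}(s)$, and the only invariant element of $\mathcal F$ is the average over all phases. Let $x_k=(X_{j,j+k})_j$. By Parseval's identity, this average has the quadratic form

$$
x_0^{\top}G^{(0)}x_0+2\sum_{k\ge1}x_k^*G^{(k)}x_k .
$$

The vector $G^{(0)}p$ has all entries equal to $1$. So the inverse of the form $G^{(0)}$ on vectors with sum zero is $(G^{(0)})^{-1}-pp^\top$. Inserting this into $\mathcal V_\sigma$ gives the formula.

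The equidistant design is invariant under the cyclic subgroup of order $2d-1$, whose invariant states are again diagonal. At diagonal states its Fisher operator equals the average over all phases, because the integrand is a trigonometric polynomial in $\theta$ of degree at most $2d-2$. ∎

## 5 Conclusions

For errors below a constant times $d^{-1/2}$, one computable number determines the worst-case cost of tomography with any family of single-copy measurements. A similar program determines rates of convergence under decay conditions in infinite dimensions, up to the square root of a logarithm. In both settings a fixed design and a suitably weighted linear estimator are enough. Maximum likelihood and quantum relative entropy regularization do not share this universal optimality.

Several questions remain open. For general measurements and $d^{-1/2}\ll\varepsilon\le1$, Proposition 3.2 shows that $\Gamma/\varepsilon^2$ is not always the answer, and we give no replacement. We have not evaluated (7) or (9) in closed form for homodyne tomography or PINEM. Finally, our results concern the worst case over a class. They leave room for large gains from positivity at particular states, such as those of low rank.

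## A Appendix

*Proof of Theorem 3.3.* Let $d=m+2$, $\rho^\dagger=\operatorname{diag}(\frac12,\frac12,0,\dots,0)$ and $b=20/m$. For $X\in V$, let $X''$ be its lower $m\times m$ block. We use the following linear coordinates on $V$:

- the number $x_0=X_{11}-X_{22}$;
- the traceless part $X^\circ$ of $X''$;
- a vector $r\in\mathbb R^{4m+3}$, consisting of $\operatorname{tr}X''-bx_0$ and the real and imaginary parts of the entries above the diagonal in the first two rows.

Define

$$
q(X):=x_0^2+m^3\|X^\circ\|_2^2+m^4|r|^2=\sum_{j=1}^k\big(\operatorname{tr}A_jX\big)^2,\qquad k=d^2-1 .
$$

Here the Hermitian matrices $A_j$ represent the scaled coordinates. Adding multiples of $I$, we arrange that $\operatorname{tr}A_j\rho^\dagger=0$. Choose $\eta>0$ with $\|\eta A_j\|\le\frac12$ for all $j$. The measurement has the $2k$ effects $(I\pm\eta A_j)/(2k)$.

*The value of $\Gamma$.* At every state $\rho\succ0$ we have $\langle X,F_\rho X\rangle\ge\lambda q(X)$ with $\lambda=\eta^2/k$. Take $\sigma=\frac14I_2\oplus\frac1{2m}I_m\in\mathcal S$, and consider the basis of $V$ dual to the unscaled coordinates. The vector dual to $x_0$ is

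$$
\operatorname{diag}\Big(\frac{1-b}2,\ \frac{-1-b}2,\ \frac bmI_m\Big),
$$

which has squared Bures norm $2+4b^2$. The vectors dual to orthonormal coordinates of $X^\circ$ have squared Bures norm $2m$. Those dual to $r$ have squared Bures norm at most $4m$. Hence, for large $m$,

$$
\lambda\Gamma\le2+4b^2+\frac{2m(m^2-1)}{m^3}+\frac{4m(4m+3)}{m^4}\le5 .
$$

*Local expansions.* Fix $m$, let $n\to\infty$, and put $u=(\lambda n)^{-1/2}$. Under $\rho^\dagger$ all outcomes are equally likely. Let $N_{j,\pm}$ be their counts, and put $\xi_j=\eta u(N_{j,+}-N_{j,-})$. By the central limit theorem, $\xi$ converges in law to a standard Gaussian vector. Split it as $(\xi_0,\Xi,\xi_r)$ according to the coordinates, so that $\Xi$ is a traceless Hermitian $m\times m$ matrix.

A Taylor expansion gives $\mathcal D_n(\rho^\dagger+uX)-\mathcal D_n(\rho^\dagger)=-\Lambda(X)+o_P(1)$, uniformly for bounded $X$, where

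$$
\Lambda(X)=\xi_0x_0+m^{3/2}\operatorname{tr}(\Xi X^\circ)+m^2\,\xi_r\cdot r-\tfrac12q(X).
$$

For the Euclidean fidelity this identity is exact after multiplying $\mathcal D_n$ by $nk$, which only rescales $\alpha_n$.

Suppose that $\rho^\dagger+uX$ is a state and $X$ is bounded. Two of its eigenvalues are $\frac12+O(u)$. The other $m$ are $O(u)$, and their sum is $u\operatorname{tr}X''+O(u^2)$. Therefore, uniformly for such $X$,

$$
\operatorname{QKL}(\rho^\dagger+uX,\rho_0)=\operatorname{QKL}(\rho^\dagger,\rho_0)-u\ln(1/u)\operatorname{tr}X''+O(u).\tag{12}
$$

If $m$ is large, the event

$$
\xi_0^2<m,\qquad|\xi_r|^2<5m,\qquad\|\Xi\|<3\sqrt m,\qquad\|\Xi\|_2^2>0.9\,m^2
$$

has limiting probability greater than $1/2$. This follows from the law of large numbers and the fact that a GUE matrix with entries of unit variance has norm $(2+o(1))\sqrt m$ with probability tending to one. We work on this event.

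*A better competitor.* Let $\rho^\dagger+uX$ be a state with $\|X\|_1\le m/400$. Then $X''\succeq0$, and $s:=\operatorname{tr}X''\le bx_0+|r|\le0.05+|r|$. We have $\operatorname{tr}(\Xi X^\circ)=\operatorname{tr}(\Xi X'')\le3\sqrt m\,s$, and so

$$
\begin{aligned}
\Lambda(X)&\le\frac m2+0.15\,m^2+(3+\sqrt{5m})\,m^2|r|-\frac{m^4|r|^2}2\\
&\le\frac m2+0.15\,m^2+(3+\sqrt{5m})^2-\frac{m^4|r|^2}4 .
\end{aligned}
$$

Let $X^\sharp\in V$ have the coordinates $x_0^\sharp=(s+3)/b$, $(X^\sharp)^\circ=m^{-3/2}\Xi$ and $r^\sharp=0$. It is block diagonal, and its lower block is $m^{-3/2}\Xi+\frac{s+3}mI\succeq0$, which has trace $s+3$. It is also bounded independently of $n$. Thus $\rho^\dagger+uX^\sharp$ is a state for large $n$. Using $(s+3)^2\le20+2|r|^2$, we get

$$
\Lambda(X^\sharp)\ge\frac12\|\Xi\|_2^2-\frac{\xi_0^2}2-(x_0^\sharp)^2\ge0.4\,m^2-\frac m2-\frac{m^2|r|^2}{200}.
$$

For large $m$ this gives $\Lambda(X^\sharp)-\Lambda(X)\ge m^2/5$. Outside an event of vanishing probability, $X^\sharp$ therefore has a strictly smaller data fidelity than $X$, simultaneously for all $X$ under consideration. By (12) it also has a smaller penalty when $n$ is large.

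Consequently no such $X$ gives a minimizer of (11), whatever $\alpha_n\ge0$ is. Hence $\|\hat\rho_n-\rho^\dagger\|_1>um/400$ with probability at least $1/2$ for large $n$. Since $u\ge\sqrt{\Gamma/(5n)}$ and $m\ge0.9\,d$, the claim follows. ∎
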